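\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Pp}{\mathbb P^1}\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Gr}{\mathcal G}\newcommand{\Cl}{\mathcal C}
\newcommand{\uA}{\underline A}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[$L^q$ dimensions and H\"older exponents]{An $L^q$ dimension formula for Furstenberg measures and the H\"older exponent of random cocycles}
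\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the $L^q$ dimensions, $1<q\le\infty$, of the Furstenberg measure of every non-elementary, finitely supported random walk on $\SL_2(\R)$ with algebraic entries. Uniform hyperbolicity, discreteness and freeness are not assumed. As an application we obtain explicit H\"older exponents for the Lyapunov exponent. For Baire generic random cocycles, and for the Anderson--Bernoulli model with rational coupling at Baire generic energies, the optimal exponent is determined within a factor of two. For symmetric algebraic walks on free groups it is determined exactly.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements}\label{intro}

The Lyapunov exponent of an irreducible product of independent random matrices, when positive, is a H\"older continuous function of the matrices, and it may be no better. Its H\"older exponent is tied to the small scale geometry of a measure on the projective line, the Furstenberg measure. We begin by describing the two objects.

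Fix a probability vector $(p_1,\dots,p_\kappa)$ with positive entries and entropy $H=-\sum p_j\log p_j$. A tuple $\uA=(A_1,\dots,A_\kappa)$ of matrices in $G=\SL_2(\R)$ determines a random cocycle with law $\mu=\sum p_j\delta_{A_j}$. If $g_n$ is a product of $n$ independent matrices of law $\mu$, the \emph{Lyapunov exponent} is $L(\uA)=\lim\frac1n\E\log\norm{g_n}$. A \emph{Furstenberg measure} is a probability measure $\nu$ on $\Pp$ with $\nu=\sum p_j\,A_j\nu$. The \emph{optimal H\"older exponent} is
$$\alpha(\uA):=\sup\{\alpha\in(0,1]:\ L\text{ is $\alpha$-H\"older on a neighborhood of $\uA$ in }G^\kappa\}.$$

Le Page \cite{LeP} proved that $\alpha(\uA)>0$ under Assumption \ref{ne} below, with no explicit value. Upper bounds start with Halperin's example for the Anderson--Bernoulli model, made rigorous by Simon and Taylor \cite{ST}. Bezerra and Duarte \cite{BD} proved the general bound $H/L$ for cocycles that are not uniformly hyperbolic. Bezerra, Cai, Duarte, Freijo and Klein \cite{BCDFK} established a Thouless formula for affine families of cocycles and deduced the same bound along such families. It is asked in \cite[Questions 2 and 4]{BD} whether $H/L$ can be attained, and whether there is a lower bound of a similar nature.

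Lower bounds require control of $\nu$ on \emph{all} small arcs. Bourgain \cite{Bou} obtained such control for the Anderson--Bernoulli model at weak disorder. Duarte, Gorodetski and Kleptsyn \cite{DGK} showed that it transfers to the fibered rotation number. Results about $\nu$-typical points do not provide it. This applies to the dimension formula of Hochman and Solomyak \cite{HS} for algebraic matrices, and to recent work on absolute continuity such as \cite{AC}.

The quantities that measure uniform behavior are the $L^q$ dimensions. For $1<q<\infty$ put
$$\tau(q):=\liminf_{\delta\to0}\frac{\log\sum_I\nu(I)^q}{\log\delta},\qquad D_q(\nu):=\frac{\tau(q)}{q-1},$$
where $I$ runs over a partition of $\Pp$ into equal arcs of length comparable to $\delta$. The \emph{Frostman dimension} $D_\infty(\nu)$ is the supremum of the $s$ such that $\nu(I)\le C_s|I|^s$ for all arcs $I$. Shmerkin \cite{Shm} computed these dimensions for exponentially separated self-similar measures. For uniformly hyperbolic, strongly Diophantine tuples, Usuki \cite{Usu} proved a dichotomy: either the analogous formula holds, or it fails for large $q$, where $\tau$ becomes linear. He also showed that failure occurs. Rush \cite{Rush} characterized $D_\infty(\nu)$ through the probabilities that the singular directions of $g_n$ fall in very small arcs. To our knowledge, no formula that evaluates $D_q(\nu)$ was available for general algebraic tuples, and uniform hyperbolicity excludes precisely the cocycles for which $L$ is irregular.

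In this paper we prove such a formula, for all $q$, and we apply it to $\alpha(\uA)$.

\subsection{The main assumptions}

\begin{assumption}[Non-elementary]\label{ne}
The semigroup generated by $\uA$ is unbounded and preserves no finite subset of $\Pp$.
\end{assumption}

Under this assumption $L>0$ and $\nu$ is unique \cite{BL}.

\begin{assumption}[Algebraic]\label{alg}
The entries of $A_1,\dots,A_\kappa$ are algebraic numbers.
\end{assumption}

Let $\Gr(g):=\sum_{n\ge0}\mu^{*n}(g)$ be the Green function of the walk. We regard points of $\Pp$ also as unit vectors. Define the critical exponents
\begin{align*}
s_q&:=\sup\Big\{s:\ \sum_g\Gr(g)^q\norm g^{2(q-1)s}<\infty\Big\}\qquad(1<q<\infty),\\
s_\infty&:=\sup\Big\{s:\ \sup_g\Gr(g)\norm g^{2s}<\infty\Big\},\\
\sigma&:=\sup\Big\{s:\ \sup_{x,y\in\Pp}\ \sum_{g:\,gx=y}\Gr(g)\norm{gx}^{2s}<\infty\Big\}.
\end{align*}
They involve only exact relations between matrices, and no information on how their images overlap. For a word $w$ in the letters $1,\dots,\kappa$, let $A_w$ and $p_w$ be the corresponding products. If $\uA$ generates a free semigroup, then $\Gr(A_w)=p_w$, and $s_q$ is the zero of the pressure function
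$$s\mapsto\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}p_w^q\norm{A_w}^{2(q-1)s}.$$
It is the R\'enyi analogue of $H/2L$. The exponent $\sigma$ measures the mass carried by cosets of point stabilizers. It plays no role under the following condition.

\begin{assumption}[Sparse stabilizers]\label{sparse}
Uniformly in $x,y\in\Pp$, the number of distinct matrices $A_w$ with $|w|\le n$ and $A_wx=y$ is $e^{o(n)}$.
\end{assumption}

This holds if the group generated by $\uA$ is free. Indeed, point stabilizers are then solvable, hence cyclic, and the number in question is $O(n)$.

\subsection{Statements}

\begin{theorem}\label{main}
Under Assumptions \ref{ne} and \ref{alg},
$$D_\infty(\nu)=\min\{1,\sigma\},\qquad D_q(\nu)=\min\Big\{1,\ s_q,\ \frac{q\,\sigma}{q-1}\Big\}\quad(1<q<\infty).$$
If Assumption \ref{sparse} also holds, then $\sigma=s_\infty$, and $D_q(\nu)=\min\{1,s_q\}$ for all $1<q\le\infty$.
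\end{theorem}

The third term accounts for the linear regime found by Usuki and identifies its slope.

Recall that $\uA$ is \emph{uniformly hyperbolic} if $\norm{A_w}$ grows exponentially in $|w|$, uniformly over all words. The law $\mu$ is \emph{symmetric} if $\mu(g)=\mu(g^{-1})$ for all $g$.

\begin{theorem}\label{holder}
Suppose that Assumptions \ref{ne}--\ref{sparse} hold and that no $A_j$ is $\pm\Id$. Then $\alpha(\uA)\ge\min\{1,s_2\}$. Moreover:
\begin{enumerate}
\item If $\mu$ is symmetric, then $\alpha(\uA)=\min\{1,s_2\}$.
\item If $\uA$ generates a free semigroup and is not uniformly hyperbolic, then $\alpha(\uA)\le2s_\infty$. In this case $s_\infty\le s_2$ and $2s_\infty<H/L$.
\end{enumerate}
The upper bounds hold along each of the affine families of \cite{BCDFK} through $\uA$.
\end{theorem}

In case (2) the optimal exponent is thus known within a factor of two, and it is never equal to $H/L$.

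\begin{corollary}\label{generic}
For a residual set of tuples $\uA\in G^\kappa$, $\kappa\ge2$, one has $D_q(\nu)=\min\{1,s_q\}$ for all $1<q\le\infty$, and $\alpha(\uA)\ge\min\{1,s_2\}$. If such a tuple is not uniformly hyperbolic, then $\alpha(\uA)\le2s_\infty$.
\end{corollary}

The Anderson model with single-site law $\sum p_j\delta_{v_j}$ corresponds, at energy $E$, to $A_j=\left[\begin{smallmatrix}v_j-E&-1\\1&0\end{smallmatrix}\right]$.

\begin{corollary}\label{anderson}
Let $v_1,\dots,v_\kappa$ be distinct rational numbers, $\kappa\ge2$. For a residual set of energies $E$, one has $D_q(\nu)=\min\{1,s_q\}$ for all $1<q\le\infty$. If such an $E$ is in the spectrum, then the optimal H\"older exponents near $E$ of the Lyapunov exponent and of the integrated density of states lie between $\min\{1,s_2\}$ and $2s_\infty$. The set contains every rational $E$ for which some prime $\mathfrak p$ satisfies $|v_j|_{\mathfrak p}\le1<|E|_{\mathfrak p}$ and $|v_i-v_j|_{\mathfrak p}=1$ for all $i\ne j$.
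\end{corollary}

\begin{example}\label{ex}
Let $\mu$ be uniform on $a^{\pm1},b^{\pm1}$, where $a=\left[\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right]$, $b=\left[\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right]$, and $k>0$ is an algebraic number for which $a,b$ generate a free group of rank two. This includes the dense set of $k$ having a Galois conjugate of modulus at least $2$. Then $\alpha(\uA)=1$ if and only if $k^2\le8/3$. For $k=32/9$ the optimal exponent is exactly $1/2$.
\end{example}

\begin{remark}
We do not remove the factor of two for non-symmetric laws, and we do not treat Lebesgue almost every tuple. Assumption \ref{alg} is used only through Lemma \ref{dioph}.
\end{remark}

The proof of Theorem \ref{main} follows the general plan of \cite{Shm}, and its one deep input is Shmerkin's inverse theorem. Linearizing the projective action is an idea from \cite{HS}, also used in \cite{Usu}. Two further ingredients are needed. Uniform contraction is replaced by the fact that a walk converging to a small arc must pass close to a specific point of the hyperbolic plane; estimates of this kind go back to Ancona \cite{Anc}, see also \cite{Gou}. The inverse theorem is then applied on many short ranges of scales to the orbit of each point. This leaves only the exact coincidences counted by $s_q$ and $\sigma$.

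Section \ref{local} studies $\nu$ at small scales, and Section \ref{flat} proves the flattening estimates. Theorem \ref{main} is proved in Section \ref{proof} and the other statements in Section \ref{appl}. The Appendix contains the Diophantine lemma.

\section{The stationary measure at small scales}\label{local}

Assumption \ref{ne} is in force from now on. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the scales involved, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The letters $c,C$ denote positive constants that may change. If $I$ is an arc, $CI$ is the concentric arc $C$ times as long.

\subsection{General properties}
We identify $\Pp$ with $\R/\pi\Z$, with the angular distance $d$. Then
\begin{equation}\label{sine}
\sin d(gx,gx')=\frac{\sin d(x,x')}{\norm{gx}\,\norm{gx'}},
\end{equation}
and $g$ is $\norm g^2$-bi-Lipschitz. We also identify the line through $(x,1)$ with the point $x$ of the boundary $\R\cup\{\infty\}$ of the upper half-plane. The two coordinates are bi-Lipschitz equivalent on bounded intervals.

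By Le Page's contraction estimate \cite[Chapter V]{BL}, there are $a,c>0$ such that
\begin{equation}\label{contr}
\sup_x\E\norm{g_nx}^{-a}\lesssim e^{-cn}.
\end{equation}
The same holds for the transposed and for the inverse matrices. The left-hand side is submultiplicative in $n$ and continuous in the tuple, so \eqref{contr} holds uniformly on a neighborhood $\mathcal U$ of $\uA$. By \eqref{sine}, each tuple in $\mathcal U$ has a unique Furstenberg measure, which therefore depends continuously on the tuple. Furstenberg's formula reads $L=\sum p_j\int\log\norm{A_jx}\,d\nu(x)$. By Guivarc'h \cite{Gui}, $D_\infty(\nu)>0$, and hence $\tau(q)>0$.

Since $\nu$ has no atoms, there is $R$ such that every rotation of $\nu$ gives mass at least $2/3$ to $[-R,R]$. After shrinking $\mathcal U$, the same $R$ works on all of it. Every $h\in G$ is a rotation followed by an affine map, so
\begin{equation}\label{shadow}
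h\nu\big([\operatorname{Re}z-R\operatorname{Im}z,\ \operatorname{Re}z+R\operatorname{Im}z]\big)\ge2/3,\qquad z=h\cdot i.
\end{equation}
Also, $\norm{gx'}\gtrsim\norm g$ for $x'$ outside an arc of $\nu$-measure at most $1/3$. So \eqref{sine} gives
\begin{equation}\label{shadow2}
g\nu\big(B(gx,C\norm{gx}^{-2})\big)\ge2/3\qquad(g\in G,\ x\in\Pp).
\end{equation}

Given a small $\delta>0$, put
$$N=N(\delta):=\lceil C_0\log(1/\delta)\rceil,\qquad \Gr_N:=\sum_{k\le N}\mu^{*k},$$
where $C_0\ge1$ is a large constant. By \eqref{contr}, for every $x$,
\begin{equation}\label{tail}
(\Gr-\Gr_N)\{g:\norm{gx}^2\le2/\delta\}\lesssim\delta^2,
\end{equation}
and the power $2$ can be increased by increasing $C_0$. Stationarity of $\nu$ under each $\mu^{*k}$ gives, for $U\subset\Pp$,
\begin{equation}\label{mass}
\Gr_N\{g:\ g\nu(U)\ge2/3\}\le\tfrac32(N+1)\,\nu(U).
\end{equation}

Fix $q\in(1,\infty)$ and write $\tau=\tau(q)$. For a finite measure $m$ on $\Pp$ or $\R$ let
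$$\norm m_\delta:=\Big(\frac1\delta\int m(B(x,\delta))^q\,dx\Big)^{1/q},\qquad S(\delta):=\norm\nu_\delta .$$
This quantity is monotone in $m$ and satisfies the triangle inequality. It is unchanged if $m$ and $\delta$ are rescaled together. For any partition into intervals $I$ of length $\asymp\delta$ we have $\norm m_\delta^q\asymp\sum_Im(I)^q$. Consequently:
\begin{itemize}
\item[(N1)] For $M\ge1$ one has $\norm m_\delta\lesssim\norm m_{M\delta}\lesssim M\norm m_\delta$. If $f$ is $M$-bi-Lipschitz, then $\norm{f_*m}_\delta\lesssim M\norm m_\delta$.
\item[(N2)] If $m=\sum_\iota m_\iota$ and $Y$ runs over a partition into intervals of length $\gtrsim\delta$, then $\norm m_\delta^q\lesssim\sum_Y\big(\sum_{\iota:\,m_\iota(Y)>0}\norm{m_\iota}_\delta\big)^q$.
\item[(N3)] $S(\delta)^q\lesssim\delta^t$ for each $t<\tau$, and this fails for each $t>\tau$.
\end{itemize}

\subsection{Localization}
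The constants in the next two lemmas are uniform on $\mathcal U$.

\begin{lemma}\label{passage}
There is $M_0$ with the following property. Put $M_k=M_0(k+1)^2$, and let $h\in G$ satisfy $|h\cdot i|\ge2$. Then, as measures on $[-1,1]$,
$$h\nu\le\sum_{k\ge0}\ \sum_{g:\,\norm{hg}^2\le M_k}\mu^{*k}(g)\;hg\nu,$$
and $\mu^{*k}\{g:\norm{hg}^2\le M_k\}\lesssim e^{-ck}$. In particular $\norm{h\nu|_{[-1,1]}}_\delta\lesssim S(\delta)$.
\end{lemma}

\begin{proof}
Build $g_k$ by multiplying on the right, and let $z_k=hg_k\cdot i$. Choose a unit vector $v$ with $\norm{h^Tv}\ge1$. Since $\norm{hg_k}\ge\norm{g_k^Th^Tv}$, estimate \eqref{contr} gives $\E\norm{hg_k}^{-a}\lesssim e^{-ck}$. The second claim follows from Markov's inequality.

The steps of $z_k$ have bounded hyperbolic length. In the disc model centered at $i$, the Euclidean distance from $z_k$ to $z_{k+1}$ is therefore $\lesssim\norm{hg_k}^{-2}$. So $z_k$ converges almost surely to a boundary point. By uniqueness of $\nu$ the limit has law $h\nu$, and its conditional law given $k$ steps is $hg_k\nu$.

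In the disc, the sets $\{|z|\ge2\}$ and $[-1,1]$ are a positive distance apart. If the limit lies in $[-1,1]$, then $\sum_k\norm{hg_k}^{-2}\gtrsim1$. For $M_0$ large this forces $\norm{hg_k}^2\le M_k$ for some $k$, and a union bound proves the first claim. The last claim follows from (N1), since $\sum_kM_ke^{-ck}<\infty$.
\end{proof}

\begin{lemma}\label{loc}
For every arc $I$ and every $\delta\lesssim1$,
$$\norm{\nu|_I}_{\delta|I|}\lesssim S(\delta)\,\nu(2I).$$
In particular $S(\delta\delta')\lesssim S(\delta)S(\delta')$.
\end{lemma}

\begin{proof}
Let $R_0$ bound the hyperbolic length of a step. Put $K_1=2e^{R_0}$ and $K_2=K_1(1+R)$. Cut $I$ into a bounded number of equal arcs $J$, and let $h$ be the rotation taking $J$ to an interval $[-r,r]$. If the number of arcs is large enough, then $K_1r\le1$ and $h^{-1}[-K_2r,K_2r]\subset2I$.

The walk $z_k=hg_k\cdot i$ starts at $i$. To converge to a point of $[-r,r]$ it must enter the half-disc $\{|z|<K_1r\}$. By \eqref{shadow} and the strong Markov property, it enters with probability at most $\frac32\nu(2I)$. One step changes $\log|z|$ by at most $R_0$, because $|dz|/|z|\le|dz|/\operatorname{Im}z$. Hence $|z_k|\ge2r$ at the time of first entrance. Rescale by $1/r$ and apply Lemma \ref{passage} from that position. This gives $\norm{h\nu|_{[-r,r]}}_{r\delta}\lesssim S(\delta)\nu(2I)$, and we sum over $J$.

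The last claim follows from (N2), applied to a partition into arcs of length $\asymp\delta'$.
\end{proof}

\begin{corollary}\label{stable}
If $t<\tau$, then $S(\delta)^q\lesssim\delta^t$ holds uniformly for all tuples in a neighborhood of $\uA$. In particular $\tau(q)$ is lower semicontinuous in $\uA$.
\end{corollary}

\begin{proof}
Let $C$ be the constant in the last claim of Lemma \ref{loc}. Choose $\delta_0<1$ with $CS(\delta_0)<\delta_0^{t/q}$. This inequality persists for nearby tuples, and it gives $S(\delta_0^n)\lesssim\delta_0^{nt/q}$.
\end{proof}

\begin{proposition}\label{upper}
$D_\infty(\nu)\le\min\{1,\sigma\}$ and $\tau\le\min\{q-1,\ (q-1)s_q,\ qD_\infty(\nu)\}$.
\end{proposition}

\begin{proof}
The bounds by $1$, $q-1$ and $qD_\infty(\nu)$ are immediate from the definitions.

Let $s<D_\infty(\nu)$ and $x,y\in\Pp$. By \eqref{shadow2}, \eqref{tail} and \eqref{mass}, the matrices with $gx=y$ and $1/\delta\le\norm{gx}^2<2/\delta$ have $\Gr$-mass $\lesssim N\delta^s+\delta^2$. Those with $\norm{gx}$ bounded have bounded mass, by \eqref{contr}. Summing over dyadic $\delta$ gives $\sigma\ge s$.

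Next consider the matrices with $1/\delta\le\norm g^2<2/\delta$, and let $g^+$ be the image of the direction most expanded by $g$. By \eqref{shadow2} and \eqref{mass}, those with $g^+$ in an arc $I$ of length $\asymp\delta$ have $\Gr_N$-mass $\lesssim N\nu(CI)$. By \eqref{tail}, the $\ell^q$ norm of $\Gr$ on this set of matrices is $\lesssim NS(\delta)+\delta^2$. Summing over dyadic $\delta$ gives $(q-1)s_q\ge\tau$.
\end{proof}

\section{Flattening}\label{flat}

In this section we assume that $\tau<q-1$.

\subsection{Convolutions}
We use the following part of Shmerkin's inverse theorem. Here $\norm\cdot_q$ is the $\ell^q$ norm of a discrete measure.

\begin{theorem}[{\cite[Theorem 2.1]{Shm}}]\label{inverse}
Given $q>1$, $\vartheta>0$ and $T_0$, there are an integer $T\ge T_0$ and $\eta>0$ such that the following holds for all large multiples $n$ of $T$. Let $m_1,m_2$ be probability measures on $2^{-n}\Z/\Z$ with $\norm{m_1*m_2}_q\ge2^{-\eta n}\norm{m_1}_q$. After translating $m_1$ by a multiple of $2^{-n}$, there are a set $\mathcal A\subset\operatorname{supp}m_1$ and integers $R_j$, $0\le j<n/T$, such that:
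\begin{enumerate}
\item $\norm{m_1|_{\mathcal A}}_q\ge2^{-\vartheta n}\norm{m_1}_q$, and the values of $m_1$ on $\mathcal A$ differ by a factor of at most $2$;
\item each dyadic interval of length $2^{-jT}$ meeting $\mathcal A$ contains exactly $R_j$ dyadic intervals of length $2^{-(j+1)T}$ meeting $\mathcal A$;
\item $T\cdot\#\{j:R_j\ge2^{(1-\vartheta)T}\}\ge\frac q{q-1}\log_2\norm{m_2}_q^{-1}-\vartheta n$.
\end{enumerate}
\end{theorem}

Convolutions on $\Pp$ are taken in the angle coordinate.

\begin{proposition}\label{linear}
For each $\beta\in(0,1)$ there is $\varepsilon>0$ such that the following holds for all small $\lambda$. Let $I$ be an arc of length $\ell\le1/2$. Let $\zeta$ be a measure of mass at most $1$ on an interval of length $\ell$, giving mass at most $\lambda^\beta$ to every interval of length $\lambda\ell$. Then
$$\norm{\zeta*(\nu|_I)}_{\lambda\ell}\le\lambda^{\tau/q+\varepsilon}\,\nu(3I).$$
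\end{proposition}

\begin{proof}
Adding a multiple of the uniform distribution, we may assume that $\zeta$ is a probability measure, at the cost of a factor $2$ in the hypothesis. Choose $\vartheta$ small, then $t<\tau$ close to $\tau$, then $T_0\ge3$ large. Let $T,\eta$ be given by Theorem \ref{inverse}, and finally choose $\varepsilon$ small.

Take a multiple $n$ of $T$ with $2^{-n}\asymp\lambda$. Rescale by $1/(4\ell)$ and translate, so that $I$ and the support of $\zeta$ lie in $[0,1/4]$. Let $m_1,m_2$ be the discretizations at scale $2^{-n}$ of $\nu|_I/\nu(I)$ and of $\zeta$.

Suppose the conclusion fails, so that
$$\nu(I)\norm{m_1*m_2}_q\gtrsim\lambda^{\tau/q+\varepsilon}\nu(3I).$$
By Lemma \ref{loc}, $\nu(I)\norm{m_1}_q\lesssim\lambda^{\tau/q-\varepsilon}\nu(3I)$. Theorem \ref{inverse} therefore applies if $2\varepsilon<\eta$. Since $\norm{m_1}_q\ge\norm{m_1*m_2}_q$, item (1) gives
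\begin{equation}\label{bigA}
\nu(I)\norm{m_1|_{\mathcal A}}_q\gtrsim2^{-(\tau/q+\varepsilon+\vartheta)n}\nu(3I).
\end{equation}
Since $\norm{m_2}_q^q\lesssim\lambda^{\beta(q-1)}$, item (3) gives
\begin{equation}\label{full}
T\cdot\#\{j:R_j\ge2^{(1-\vartheta)T}\}\ge(\beta-\vartheta)n-O(1).
\end{equation}

For $j\ge1$ let $\mathcal A_j$ be the family of arcs of $\Pp$ that correspond to the dyadic intervals of length $2^{-jT}$ meeting $\mathcal A$. Put
$$c_j:=\log_2\#\mathcal A_j+\frac q{\#\mathcal A_j}\sum_{J\in\mathcal A_j}\log_2\nu(3J).$$
Let $J\in\mathcal A_j$, and let $J'$ run over its $R_j$ subarcs in $\mathcal A_{j+1}$. The arcs $3J'$ lie in $\frac32J$ and cover each point at most three times. Using Lemma \ref{loc} for the arc $\frac32J$, we get
$$\sum_{J'}\nu(3J')^q\le C_t\,2^{-tT}\nu(3J)^q,\qquad\sum_{J'}\nu(3J')\le3\,\nu(3J),$$
with $C_t$ independent of $T$. Apply concavity of the logarithm to each of these two sums, and average over $J$. Since $R_j$ does not depend on $J$,
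$$c_{j+1}\le c_j-\max\{tT,\ (q-1)\log_2R_j\}+C'_t,$$
with $C'_t$ independent of $T$.

At the first level, $c_1\le T+q\log_2\nu(3I)$. At the last level, item (1) gives $c_{n/T}\ge q\log_2\big(\nu(I)\norm{m_1|_{\mathcal A}}_q\big)-q$. Sum over $j$, use \eqref{bigA} and \eqref{full}, and divide by $n$. We obtain
$$\tau+q\varepsilon+q\vartheta\ \ge\ t+(\beta-\vartheta)\big((q-1)(1-\vartheta)-t\big)-C'_t/T-O(1/n).$$
Since $\beta(q-1-\tau)>0$, this is false for our choice of constants and large $n$.
\end{proof}

\subsection{The projective action}
For a finitely supported measure $\theta$ on $G$ and a measure $m$ on $\Pp$, write $\theta\cdot m=\int um\,d\theta(u)$.

\begin{proposition}\label{nonlinear}
For each integer $K\ge2$ there is $\varepsilon>0$ such that the following holds for all small $\lambda$. Let $\theta$ be a finitely supported probability measure on $\{u\in G:\norm{u-\Id}\le\lambda\}$. Call a pair $(u,x)$ \emph{light} if
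$$\theta\{u':\ d(u'x,ux)\le\lambda^{K-1}\}\le\lambda.$$
Let $m$ be the image under $(u,x)\mapsto ux$ of the restriction of $\theta\times\nu$ to the light pairs. Then $\norm m_{\lambda^K}\le\lambda^{K\tau/q+\varepsilon}$.
\end{proposition}

\begin{proof}
In the angle coordinate, $ux=x+\varphi_u(x)$ with $|\varphi_u|,|\varphi_u'|\le C_1\lambda$. For $1\le j\le K$ let $\mathcal I_j$ be a partition of $\Pp$ into arcs with lengths in $[\lambda^j/2,\lambda^j]$. For $I\in\mathcal I_j$ fix a point $x_I\in I$, and let $\zeta_I$ be the law of $\varphi_u(x_I)$ under $\theta$. Note that
\begin{equation}\label{lin}
ux=x+\varphi_u(x_I)+O(\lambda^{j+1})\qquad(x\in6I).
\end{equation}
Put $\beta=1/K$ and $C_2=1+4C_1$. Say that $u$ is \emph{spread} at $I\in\mathcal I_j$ if $b=\varphi_u(x_I)$ satisfies
$$\zeta_I(B(b,\lambda^{j+1}))\le\lambda^\beta\,\zeta_I(B(b,C_2\lambda^j)),$$
where the balls are closed.

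\emph{Step 1: a light pair is spread at some scale.} Fix $(u,x)$. Let $I_j\in\mathcal I_j$ contain $x$, and put $b_j=\varphi_u(x_{I_j})$ and $w_j=\zeta_{I_j}(B(b_j,C_2\lambda^j))$. Then $w_1=1$. From $x_{I_j}$ to $x_{I_{j+1}}$ each difference $\varphi_{u'}-\varphi_u$ changes by at most $4C_1\lambda^{j+1}$. Hence $w_{j+1}\ge\zeta_{I_j}(B(b_j,\lambda^{j+1}))$.

If $u$ is spread at none of $I_1,\dots,I_{K-1}$, it follows that $w_K>\lambda$. The elements $u'$ counted by $w_K$ satisfy $d(u'x,ux)\lesssim\lambda^K$, so $(u,x)$ is not light. Therefore $m\le\sum_{j=1}^{K-1}m_j$, where
$$m_j:=\sum_{I\in\mathcal I_j}\int_{\{u\text{ spread at }I\}}u(\nu|_I)\,d\theta(u).$$

\emph{Step 2: the scales below $r=\lambda^{j+1}$.} Fix $j$ and $t<\tau$. Let $\zeta'_I\le\zeta_I$ be the part coming from the $u$ that are spread at $I$, and put
$$\tilde m_j:=\sum_{I\in\mathcal I_j}\zeta'_I*(\nu|_{2I}).$$
Cut each $I$ into equal arcs $I'$ of length $\asymp r$. By Lemma \ref{loc} and (N1),
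$$\norm{u(\nu|_{I'})}_{\lambda^K}\lesssim(\lambda^K/r)^{t/q}\,\nu(2I').$$
If $uI'$ meets an arc $Y$ of length $\asymp r$, then $2I'+\varphi_u(x_I)\subset CY$ by \eqref{lin}. The arcs $2I'$ lie in $2I$ and have bounded overlap. So (N2) gives
\begin{equation}\label{below}
\norm{m_j}_{\lambda^K}\lesssim(\lambda^K/r)^{t/q}\Big(\sum_Y\tilde m_j(CY)^q\Big)^{1/q}\lesssim(\lambda^K/r)^{t/q}\norm{\tilde m_j}_r .
\end{equation}

\emph{Step 3: the scales between $r$ and $\lambda^j$.} Cut $\R$ into intervals $Q$ of length $\lambda^j$, and let $Q^+=(2C_2+1)Q$. By the definition of spreading, $\zeta'_I|_Q$ gives mass at most $\lambda^\beta\zeta_I(Q^+)$ to each interval of length $r$. Apply Proposition \ref{linear}, with $\beta/2$, to the arc $2I$ and the measure $\zeta'_I|_Q/\zeta_I(Q^+)$. It gives $\varepsilon_0>0$, independent of $t$, with
$$\norm{(\zeta'_I|_Q)*(\nu|_{2I})}_r\lesssim\lambda^{\tau/q+\varepsilon_0}\,\zeta_I(Q^+)\,\nu(6I).$$

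Let $Y$ be an arc of length $\asymp\lambda^j$, and suppose that $2I+Q$ meets $Y$. If $x\in6I$ and $\varphi_u(x_I)\in Q^+$, then $ux\in CY$ by \eqref{lin}. Each pair $(u,x)$ arises in this way from boundedly many $(I,Q)$. The sum of $\zeta_I(Q^+)\nu(6I)$ over these $(I,Q)$ is therefore $\lesssim(\theta\cdot\nu)(CY)$. By (N2), the triangle inequality and (N1),
$$\norm{\tilde m_j}_r\lesssim\lambda^{\tau/q+\varepsilon_0}\norm{\theta\cdot\nu}_{\lambda^j}\lesssim\lambda^{\tau/q+\varepsilon_0}\lambda^{jt/q}.$$
Together with \eqref{below}, this gives $\norm{m_j}_{\lambda^K}\lesssim\lambda^{((K-1)t+\tau)/q+\varepsilon_0}$. We finish by taking $t$ close to $\tau$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We now add Assumption \ref{alg}. We write $X\lessapprox Y$ if $X\le(\log\frac1\delta)^CY$ for all small $\delta$.

\subsection{Clusters}
Fix $q$ with $\tau<q-1$, and a number $\gamma\in(0,1)$ to be chosen later. Let $C_*$ be the constant of Lemma \ref{dioph}, and fix an integer $K$ with $\gamma(K-1)>C_*C_0$. For small $\delta$ put
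$$\lambda=\delta^\gamma,\qquad\Delta=\lambda^K,$$
so that $2\lambda^{K-1}\le e^{-C_*N}$ and $\Delta\le\delta$. Let $\varepsilon$ be given by Proposition \ref{nonlinear}. The number $t<\tau$ will be chosen last.

Partition $\Pp$ into equal arcs $I$ of length $\asymp\delta$. Let $h_I\in G$ be a dilation $z\mapsto rz$ followed by a rotation, chosen so that $h_I[-1,1]=I$. Then $\norm{h_I}^2\asymp1/\delta$ and $|h_I^{-1}\cdot i|\ge2$. Define
$$\Gamma_I:=\{g\in\operatorname{supp}\Gr_N:\ \norm{h_I^{-1}g}^2\le M_N\},\qquad W_I:=\Gr_N(\Gamma_I).$$
Every $g\in\Gamma_I$ satisfies $\norm g^2\gtrapprox1/\delta$. By \eqref{shadow} it also satisfies $g\nu(I^+)\ge2/3$, where $I^+$ is $I$ enlarged by a power of $\log\frac1\delta$. So each $g$ lies in $\lessapprox1$ of the sets $\Gamma_I$, and \eqref{mass} gives
\begin{equation}\label{W}
\sum_IW_I\lessapprox1,\qquad\sum_IW_I^q\lessapprox\delta^t .
\end{equation}

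As $G$ has dimension three, we can partition $\Gamma_I$ into $\lessapprox\lambda^{-3}$ \emph{clusters} $\Cl$, each containing an element $g_\Cl$ such that $\norm{g_\Cl^{-1}g-\Id}\le\lambda$ for all $g\in\Cl$. Let $W_\Cl=\Gr_N(\Cl)$. Let $\theta_\Cl$ be the law of $u=g_\Cl^{-1}g$ when $g$ has law $\Gr_N|_\Cl/W_\Cl$. Finally let $X_\Cl=g_\Cl^{-1}h_I[-2,2]$.

Apply Lemma \ref{passage} with $h=h_I^{-1}$. If $C_0$ is large, the terms with $k>N$ contribute $\lesssim\delta^3S(\Delta)$ to the norm at scale $\Delta$. The other terms are bounded by
$$\sum_\Cl W_\Cl\;(h_I^{-1}g_\Cl)(\theta_\Cl\cdot\nu).$$
Here $\norm{h_I^{-1}g_\Cl}\lessapprox1$ and $u$ moves points by $O(\lambda)$. Hence only points $x\in X_\Cl$ can be sent into $[-1,1]$. Using (N1), and summing over $I$, we obtain
\begin{equation}\label{star}
S(\delta\Delta)^q\lessapprox\sum_I\Big(\sum_{\Cl\subset\Gamma_I}W_\Cl\,\norm{\theta_\Cl\cdot(\nu|_{X_\Cl})}_\Delta\Big)^q+\delta^{2q}\Delta^t.
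\end{equation}

By Proposition \ref{nonlinear} and \eqref{W}, the light pairs of all the clusters contribute $\lessapprox\delta^t\Delta^\tau\lambda^{q\varepsilon}$ to \eqref{star}. In each of the next two subsections we show, under a hypothesis to be refuted, that for a suitable $\gamma$,
\begin{equation}\label{goal}
\text{the remaining pairs contribute }\lessapprox\delta^{\tau+\eta}\Delta^t,\text{ with $\eta>0$ independent of $t$}.
\end{equation}
Taking $t$ close to $\tau$ then gives $S(\delta\Delta)^q\lesssim(\delta\Delta)^{\tau+\eta'}$ for some $\eta'>0$ and all small $\delta$. Since $\delta\Delta$ is a fixed power of $\delta$, this contradicts (N3).

We record how the Diophantine lemma applies. Let $u,u'$ correspond to $g,g'\in\Cl$, and suppose that $d(u'x,ux)\le\lambda^{K-1}$. Then $u^{-1}u'=g^{-1}g'$ is a product of at most $2N$ of the matrices $A_j^{\pm1}$, and it moves $x$ by at most $e^{-C_*N}$. By Lemma \ref{dioph},
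\begin{equation}\label{exact}
g'x'=gx'\quad\text{for a point $x'$ depending only on $x$ and $N$, with }d(x,x')\le\delta .
\end{equation}

\subsection{The Frostman dimension}
Write $D=D_\infty(\nu)$, and suppose that $D<\min\{1,\sigma\}$. Choose $s$ and $\gamma$ with $D<s-5\gamma<s<\sigma$. Then choose $q$ so large that
$$qD<q-1,\qquad qD<(s-5\gamma)(q-1).$$
Since $\tau\le qD<q-1$, the previous subsection applies.

Let $\Cl$ be a cluster with $W_\Cl\ge\delta^{s-2\gamma}$, and let $x\in X_\Cl$. For $g'\in\Cl$, the point $h_I^{-1}g'x'$ lies in $[-3,3]$, and $h_I$ contracts this interval by a factor $\asymp\delta$. Hence $\norm{g'x'}^2\gtrapprox1/\delta$. By \eqref{exact} and the definition of $\sigma$, for every $u$ in the support of $\theta_\Cl$,
$$W_\Cl\;\theta_\Cl\{u':d(u'x,ux)\le\lambda^{K-1}\}\lessapprox\delta^s.$$
For small $\delta$ the left-hand side is thus at most $\lambda W_\Cl$. So all pairs $(u,x)$ with $x\in X_\Cl$ are light.

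The other clusters in $\Gamma_I$ have total mass $W'_I\lessapprox\delta^{s-5\gamma}$. Since $\norm{\theta_\Cl\cdot\nu}_\Delta^q\lesssim\Delta^t$, by \eqref{W} they contribute
$$\lessapprox\Delta^t\,\big(\max_IW'_I\big)^{q-1}\sum_IW_I\lessapprox\delta^{(s-5\gamma)(q-1)}\Delta^t .$$
This is \eqref{goal}, a contradiction. With Proposition \ref{upper}, we conclude that $D=\min\{1,\sigma\}$.

\subsection{Finite $q$}
Suppose that $\tau<\min\{q-1,\ (q-1)s_q,\ qD\}$. Choose $s<D$, $\tilde t<(q-1)s_q$ and $\gamma$ such that $\min\{qs,\tilde t\}-4q\gamma>\tau$. Call an atom $u$ of $\theta_\Cl$ \emph{large} if $\theta_\Cl(u)>\lambda/2$.

The clusters in $\Gamma_I$ have $\lessapprox\lambda^{-4}$ large atoms in total. By H\"older's inequality, the large atoms contribute
$$\lessapprox\Delta^t\lambda^{-4q}\sum_I\sum_{g\in\Gamma_I}\Gr(g)^q\lessapprox\Delta^t\lambda^{-4q}\,\delta^{\tilde t}\sum_g\Gr(g)^q\norm g^{2\tilde t}\lesssim\delta^{\tilde t-4q\gamma}\Delta^t.$$

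Now let $u$ be an atom that is not large, and let $X_u$ be the set of $x$ for which $(u,x)$ is not light. For $x\in X_u$, the atoms $u'\ne u$ with $d(u'x,ux)\le\lambda^{K-1}$ have total mass greater than $\lambda/2$. The matrix $u^{-1}u'$ is close to $\Id$ and different from it, so it has at most two fixed points. By \eqref{exact}, a given $u'$ occurs only for $x$ within $\delta$ of these points.

It follows that a $3\delta$-separated subset of $X_u$ has at most $4/\lambda$ elements. So $X_u$ is covered by $4/\lambda$ arcs of length $6\delta$. By Lemma \ref{loc}, and since $s<D$,
$$\norm{u(\nu|_{X_u})}_\Delta\lesssim\lambda^{-1}\delta^s(\Delta/\delta)^{t/q}.$$
By \eqref{W}, these pairs contribute $\lessapprox\delta^{qs-q\gamma}\Delta^t$.

We have again obtained \eqref{goal}, a contradiction. With Proposition \ref{upper}, we conclude that $\tau=\min\{q-1,\ (q-1)s_q,\ qD\}$. Since $D=\min\{1,\sigma\}$ and $q>q-1$, this is the stated formula.

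\subsection{Sparse stabilizers}
Taking for $x$ the direction most expanded by $g$ shows that $\sigma\le s_\infty$. Conversely, suppose that Assumption \ref{sparse} holds, and let $0<s<s_\infty$. Consider the matrices with $gx=y$ and $1/\delta\le\norm{gx}^2<2/\delta$. Their $(\Gr-\Gr_N)$-mass is $\lesssim\delta^s$ by \eqref{tail}, if $C_0$ is large. At most $\delta^{-o(1)}$ of them are in the support of $\Gr_N$, and each has $\Gr(g)\lesssim\delta^s$. Summing over dyadic $\delta$ gives $\sigma\ge s$. Hence $\sigma=s_\infty$.

The terms of a convergent series are bounded, so $(q-1)s_q\le qs_\infty$. The third term in the formula is therefore redundant, and Theorem \ref{main} is proved.\qed

\medskip
By \eqref{contr}, $\sum_g\Gr(g)\norm g^{-\eta}<\infty$ for every $\eta>0$. This implies $s_q\ge s_\infty$. So under Assumption \ref{ne} alone,
\begin{equation}\label{sq}
s_\infty\le s_q\le\frac q{q-1}\,s_\infty .
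\end{equation}

\section{Applications}\label{appl}

Let $\nu^-$ be the Furstenberg measure of the inverse tuple $(A_1^{-1},\dots,A_\kappa^{-1})$. The exponents $s_q$, the Lyapunov exponent and the three assumptions are unchanged by passing to the inverse tuple.

\subsection{H\"older continuity of the Lyapunov exponent}
The identity \eqref{diff} below is the counterpart for $L$ of the formula of \cite{DGK} for the rotation number.

\begin{proposition}\label{lower}
Under Assumption \ref{ne}, $\alpha(\uA)\ge\frac12\big(D_2(\nu)+D_2(\nu^-)\big)$.
\end{proposition}

\begin{proof}
Let $0<\alpha<\alpha'<\frac12(D_2(\nu)+D_2(\nu^-))$, and let $\uA',\uA''$ be close to $\uA$. Let $\nu'$ be the Furstenberg measure of $\uA'$, and $\nu''$ that of the inverse of $\uA''$. Take $q=2$. By Cauchy--Schwarz and Corollary \ref{stable}, uniformly for $g$ in a compact set,
$$(g\nu'\times\nu'')\{(x,y):d(x,y)\le\delta\}\lesssim\norm{\nu'}_\delta\norm{\nu''}_\delta\lesssim\delta^{\alpha'}.$$
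So $\iint|gx\wedge y|^{-\alpha}\,d\nu'(x)\,d\nu''(y)$ is uniformly bounded. For positive $u,v$ we have $|\log u-\log v|\le\alpha^{-1}|u-v|^\alpha(u^{-\alpha}+v^{-\alpha})$. Hence
$$\Lambda(g):=\iint\log|gx\wedge y|\,d\nu'(x)\,d\nu''(y)$$
is $\alpha$-H\"older on compact sets, uniformly in $\uA'$ and $\uA''$.

Furstenberg's formula and the stationarity of $\nu'$ give $\sum p_j\Lambda(A'_j)=L(\uA')+\Lambda(\Id)$. Since $|gx\wedge y|=|x\wedge g^{-1}y|$, the same argument for $\nu''$ gives $\sum p_j\Lambda(A''_j)=L(\uA'')+\Lambda(\Id)$. Therefore
\begin{equation}\label{diff}
L(\uA')-L(\uA'')=\sum_jp_j\big(\Lambda(A'_j)-\Lambda(A''_j)\big),
\end{equation}
and the proposition follows.
\end{proof}

With Theorem \ref{main}, this proves the lower bound in Theorem \ref{holder}.

\subsection{Limitations on the regularity}
The affine families of \cite{BCDFK} are the tuples $\uA_t$ with entries $A_j(\Id+tE_j)$, where $E_j^2=0$ and $E_iA_jE_j\ne0$ for all $i,j$, and the quadratic forms $v\wedge E_jv$ all have the same sign. Replacing $t$ by $-t$ if necessary, we take this sign to be nonnegative. Such families exist whenever no $A_j$ is $\pm\Id$.

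The matrices of $\uA_t$ lift to maps of the universal cover $\R$ of $\Pp$ that are increasing in the point and nondecreasing in $t$. The fibered rotation number $\rho(t)$ is the almost sure limit of the lifted angle after $n$ steps, divided by $\pi n$. We use the following facts from \cite[Theorem 1.1 and Sections 3, 4.3 and 5.2]{BCDFK}; the third is deduced there from \cite{GK}.
\begin{itemize}
\item[(T1)] The measure $d\rho$ has compact support, and $L(\uA_t)=\text{const}+\int\log|t-s|\,d\rho(s)$.
\item[(T2)] Any product of two matrices of $\uA_t$ moves every direction with angular speed, in $t$, bounded below on compact intervals.
\item[(T3)] If $\uA_0$ is not uniformly hyperbolic, then $\rho$ is not constant on any neighborhood of $0$.
\end{itemize}

Let $\Phi_t(\delta)$ be the probability that $d(x,y)\le\delta$, where $x$ and $y$ are independent and have the laws $\nu$ and $\nu^-$ of $\uA_t$. The next lemma is a version of the counting of matchings in \cite{ST,BD,BCDFK}.

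\begin{lemma}\label{match}
Let $\uA_{t_0}$ be non-elementary, and let $0<\alpha<1$.
\begin{enumerate}
\item If $t\mapsto L(\uA_t)$ is $\alpha$-H\"older near $t_0$, then so is $\rho$.
\item If $\rho$ is $\alpha$-H\"older near $t_0$, then $\Phi_{t_0}(\delta)\lesssim\delta^\alpha\log(1/\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T1) and the Poisson integral formula for $\log|\cdot-s|$,
$$\frac12\int\log\Big(1+\frac{\delta^2}{(s-t)^2}\Big)d\rho(s)=\frac1\pi\int\big(L(\uA_{t+r})-L(\uA_t)\big)\frac{\delta\,dr}{\delta^2+r^2}.$$
For $t$ near $t_0$ the right-hand side is $O(\delta^\alpha)$, because $L(\uA_r)=O(\log(2+|r|))$. The left-hand side is $\gtrsim d\rho([t-\delta,t+\delta])$. This proves (1).

For (2), split a long random product into blocks of length $2N+2$, and give each factor its own parameter. Let $Z$ be the integer part of $1/\pi$ times the lifted angle of the image of a fixed vector. Then $Z$ is nondecreasing in each parameter. Put $t_\pm=t_0\pm C\delta$. We raise all parameters from $t_-$ to $t_+$, one block at a time, starting from the block applied first. Within a block we proceed in three stages. We first raise the $2N$ outer parameters to $t_0$, then the two middle ones from $t_-$ to $t_+$, and then the outer ones to $t_+$.

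Consider the second stage. Let $x$ be the direction reached after the two middle factors when their parameter is $t_0$. Let $y$ be the preimage of the horizontal direction under all the later factors. By (T2), for $C$ large, $Z$ increases by at least one if $d(x,y)\le3\delta$.

The point $x$ is the image, under $N+2$ independent matrices of $\uA_{t_0}$, of a direction that depends only on the earlier blocks. The point $y$ is the image, under $N$ independent inverse matrices, of a direction that depends only on the later blocks. By \eqref{sine} and \eqref{contr}, with probability at least $1-\delta$ they lie within $\delta$ of independent points with laws $\nu$ and $\nu^-$. So each block raises $\E Z$ by at least $\Phi_{t_0}(\delta)-\delta$. Letting the number of blocks tend to infinity gives
$$\rho(t_+)-\rho(t_-)\ge\frac{\Phi_{t_0}(\delta)-\delta}{2N+2},$$
which proves (2).
\end{proof}

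\begin{proof}[Proof of Theorem \ref{holder}, items (1) and (2)]
If $\mu$ is symmetric, then $\nu^-=\nu$ and $\Phi_0(\delta)\asymp S(\delta)^2$ with $q=2$. Lemma \ref{match} gives $\alpha(\uA)\le D_2(\nu)$, and (1) follows from Theorem \ref{main}.

The proof of (2) uses only Assumption \ref{ne} and the hypotheses in (2). Let $\varrho$ denote the spectral radius. We first observe that for $s>0$,
\begin{equation}\label{jsr}
p_w\,\varrho(A_w)^{2s}\le1\ \text{ for all }w\quad\Longrightarrow\quad\sup_wp_w\norm{A_w}^{2s}<\infty .
\end{equation}
Indeed, the semigroup of the matrices $B_w=p_w^{1/2s}A_w$ then has bounded traces. It is irreducible and contains an element with distinct real eigenvalues, so it spans the space of $2\times2$ matrices by Burnside's theorem. As the trace form is nondegenerate, the semigroup is bounded.

Let $s_\infty<s<1/2$. By \eqref{jsr} there is a word $w$ with $p_w\varrho(A_w)^{2s}>1$. For $t$ in a small interval around $0$, the product along $w$ still satisfies this inequality. It is hyperbolic, with spectral radius $\varrho_t$ and with attracting and repelling directions $x_t$ and $y_t$ that vary little.

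By (T3), there are words $w'$ along which the lifted angle varies by an arbitrarily large amount over this interval. By the intermediate value theorem, for some $w'$ and some $t$ in the interval, the product along $w'$ sends $x_t$ to $y_t$. Now use the stationarity of $\nu$ with $n$ copies of $w$ followed by $w'$, and that of $\nu^-$ with $n$ copies of the inverse of $w$. Each of the two measures gives mass $\gtrsim p_w^n$ to an arc of length $O(\varrho_t^{-2n})$ around $y_t$. Hence
$$\Phi_t(C\varrho_t^{-2n})\gtrsim p_w^{2n}.$$
Since $p_w\varrho_t^{2s}>1$, Lemma \ref{match} shows that neither $\rho$ nor $L$ is $2s$-H\"older near $t$. The interval was arbitrarily small, so $\alpha(\uA)\le2s_\infty$.

The inequality $s_\infty\le s_2$ is part of \eqref{sq}. Finally, suppose that $s:=H/2L\le s_\infty$. Considering powers of words shows that the hypothesis of \eqref{jsr} holds. So $|v|_*:=\sup_w\norm{B_wv}$, with the empty word included, is a norm satisfying $|B_jv|_*\le|v|_*$. Furstenberg's formula is valid in any norm, and it gives
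$$\sum_jp_j\int\log\frac{|B_jx|_*}{|x|_*}\,d\nu(x)=L-\frac H{2s}=0.$$
Hence $|B_jx|_*=|x|_*$ for all $j$ and all $x$ in the invariant set $\operatorname{supp}\nu$. Then $\norm{A_w}\gtrsim p_w^{-1/2s}$ for all $w$, so $\uA$ is uniformly hyperbolic. This contradiction proves that $2s_\infty<H/L$.
\end{proof}

\subsection{Typical cocycles and the Anderson model}

\begin{proof}[Proof of Corollary \ref{generic}]
Non-elementary tuples form an open dense set. Algebraic tuples that freely generate a free group are dense. Indeed, $\SL_2(\Q(\sqrt2))$ is dense in $G\times G$ through its two real embeddings, and we may require the conjugate tuple to be a Schottky tuple. Tuples generating a free semigroup form a $G_\delta$ set, which is therefore residual.

For any tuple let $\hat s_q$ be the critical exponent of $\sum_wp_w^q\norm{A_w}^{2(q-1)s}$. It equals $s_q$ when the semigroup is free. By submultiplicativity, for $s\ge0$ the series converges if and only if the sum over the words of some fixed length is less than $1$. So $\hat s_q$ is lower semicontinuous, and by Corollary \ref{stable} so is $D_q(\nu)$.

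The functions $D_q(\nu)$ and $\min\{1,\hat s_q\}$ agree on a dense set, by Theorem \ref{main}. They therefore agree at their common points of continuity, which form a residual set. Intersect these sets over rational $q$, and do the same for $\nu^-$.

By H\"older's inequality, $\tau(q)$ and $(q-1)s_q$ are concave in $q$, hence continuous. So the formula extends to all finite $q$. It extends to $q=\infty$ by \eqref{sq} and the inequalities $(q-1)D_\infty(\nu)\le\tau(q)\le qD_\infty(\nu)$. The bounds on $\alpha(\uA)$ follow from Proposition \ref{lower} and from the proof of item (2) above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anderson}]
It is classical that the tuple is non-elementary at every energy, and that it is not uniformly hyperbolic when $E$ is in the spectrum. Varying $E$ gives an affine family with $E_j=\left[\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right]$, and $d\rho$ is the density of states measure.

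Let $E$ and $\mathfrak p$ be as in the statement, and extend $|\cdot|=|\cdot|_{\mathfrak p}$ to $\R$. A word of length $n$ sending $x$ to $y$ gives an orbit
$$x_0=x,\qquad x_{k+1}=a_k-1/x_k,\qquad x_n=y,$$
where each $a_k$ is one of the numbers $v_j-E$. These numbers have absolute value $|E|>1$ and mutual distances $1$. Let $k_0$ be the first index with $|x_{k_0}|\ge1$, allowing $x_{k_0}=\infty$, and let $k_0=n$ if there is none.

For $k\le k_0-2$ we have $|a_k-1/x_k|<1$, so these letters are determined successively by $x$. For $k>k_0$ we have $|x_k|=|E|$, and hence $|x_{k+1}-a_k|<1$. So these letters are determined successively, in reverse order, by $y$. There are thus at most $\kappa^2(n+1)$ such words, and Assumption \ref{sparse} holds. The same argument with $x=\infty$ shows that $A_w\infty$ determines $w$, so the semigroup is free.

Theorems \ref{main} and \ref{holder} now apply, and Lemma \ref{match} transfers both bounds to the integrated density of states. These energies are dense in $\R$. The argument of the previous proof, carried out on the energy line, gives the residual set.
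\end{proof}

\begin{proof}[Proof of the claims in Example \ref{ex}]
On the free group, $\Gr(g)=\frac32\,3^{-|g|}$, where $|g|$ is the reduced length. By Theorem \ref{holder}, $\alpha(\uA)$ is the minimum of $1$ and the critical exponent of
$$\sum_n9^{-n}\sum_{|g|=n}\norm g^{2s}.$$

We have $\sum_{|g|=1}gg^T=(4+2k^2)\Id$. Hence $\sum_{|g|=n}gg^T=c_n\Id$, where $c_{n+1}=(4+2k^2)c_n-3c_{n-1}$ for $n\ge2$. So $\sum_{|g|=n}\norm g^2\asymp\xi^n$, where $\xi>3$ solves $\xi+3/\xi=4+2k^2$. If $\xi\le9$, the series converges for all $s<1$ by H\"older's inequality. If $\xi>9$, it diverges for some $s<1$, since $\norm g\le C^{|g|}$. Finally, $\xi\le9$ if and only if $k^2\le8/3$.

Now let $k\ge2$. Let $g$ be a nonempty reduced word, let $v$ be a coordinate vector, and let $M\ge m$ be the absolute values of the coordinates of $gv$. If $g$ begins with $a^{\pm1}$, then the first coordinate is the larger one, and the product of the coordinates has sign $\pm$ or is zero. The same holds for $b^{\pm1}$ and the second coordinate. By induction, the three letters that may be put in front of $g$ change $(M,m)$ into
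$$(M+km,\ m),\qquad(kM+m,\ M),\qquad(kM-m,\ M).$$
So $\sum_{|g|=n}\norm g$ grows like the $n$-th power of the top eigenvalue of $\left[\begin{smallmatrix}2k+1&k\\2&1\end{smallmatrix}\right]$. For $k=32/9$ this eigenvalue is $9$. The series then diverges at $s=1/2$, and it converges for $s<1/2$ by H\"older's inequality.
\end{proof}

\section{Appendix: a Diophantine fact}

\begin{lemma}\label{dioph}
Under Assumption \ref{alg} there is $C_*\ge1$ with the following property. For every $N\ge1$ and $x\in\Pp$ there is $x'\in\Pp$, with $d(x,x')\le e^{-N}$, that is fixed by every product $h$ of at most $2N$ of the matrices $A_j^{\pm1}$ satisfying $d(hx,x)\le e^{-C_*N}$.
\end{lemma}

\begin{proof}
Conjugating by the rotation through $\pi/2$ if necessary, we may assume that $x$ corresponds to a number in $[-1,1]$. If every such $h$ is $\pm\Id$, take $x'=x$.

For $h=\left[\begin{smallmatrix}h_{11}&h_{12}\\h_{21}&h_{22}\end{smallmatrix}\right]\ne\pm\Id$, the finite fixed points of $h$ are the roots of the nonzero polynomial
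$$P_h(z)=h_{21}z^2+(h_{22}-h_{11})z-h_{12}.$$
Its coefficients lie in a fixed number field and have logarithmic height $O(N)$. So its roots have bounded degree and logarithmic height $O(N)$. By Liouville's inequality there is $C\ge1$ with two properties. Every nonzero coefficient of such a polynomial has modulus at least $e^{-CN}$. Any two distinct roots, of the same polynomial or of two different ones, are at least $e^{-CN}$ apart.

If $d(hx,x)\le e^{-C_*N}$, then $|P_h(x)|\le e^{O(N)-C_*N}$. For $C_*$ large, $P_h$ therefore has a complex root within $e^{-(C+2)N}$ of $x$. All roots obtained in this way coincide. The complex conjugate of this common root is another such root, so it is real. We take it as $x'$.
\end{proof}

\end{document}
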